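\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\G}{\mathbf G}
\newcommand{\A}{\mathbf A}
\newcommand{\FF}{\mathcal F}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[The rates of growth in linear groups and in products]
{The rates of growth in linear groups and in products of acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

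\begin{abstract}
Fujiwara proved that the growth rates of an equationally Noetherian group form a well-ordered set, provided that the group has a non-elementary acylindrical action on a hyperbolic space and a fixed power of every finite generating set contains a hyperbolic element. We extend this to the equationally Noetherian groups that are, up to finite index and finite kernel, subdirect products of groups with such an action and of linear groups with no infinite solvable normal subgroup (Theorem \ref{main}). In particular, the assumption on generating sets is unnecessary for linear acylindrically hyperbolic groups, and the conclusion holds for lattices in semisimple Lie groups of any rank.

For linear groups the result is uniform. For fixed $d\ge2$, the growth rates of all finitely generated subgroups of $GL_d(K)$ with no infinite unipotent normal subgroup, over all fields $K$, form one well-ordered set, of order type $\omega^\omega$ (Theorem \ref{uniform}).
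\end{abstract}
\maketitle

\section{Introduction}

\subsection{Definitions and results}

Generating sets in this paper are finite and symmetric. If $S$ generates $G$, we write $S^r$ for the set of products of at most $r$ elements of $S$. The {\it growth rate} of $(G,S)$ is
$$e(G,S)=\lim_{r\to\infty}|S^r|^{1/r}=\inf_{r\ge 1}|S^r|^{1/r},$$
and $\xi(G)\subset\R$ is the set of these numbers as $S$ varies.

Fujiwara and Sela \cite{FS} proved that $\xi(G)$ is well-ordered for a non-elementary hyperbolic group $G$. They showed that its order type is at least $\omega^\omega$, with equality for free groups, and conjectured that equality always holds. Fujiwara \cite[Theorems 1.1 and 3.1]{F} extended the well-orderedness to the equationally Noetherian groups of the first of the following two types. The terminology is recalled in Sections \ref{sec.wpd} and \ref{sec.limit}.

\begin{definition}
Let $H$ be a finitely generated group.
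\begin{enumerate}
\item $H$ is {\it of hyperbolic type} if it is not virtually cyclic, and there are an action of $H$ on a geodesic hyperbolic space, an integer $M$ and a function $D$ such that $S^M$ contains a $D$-WPD element for every generating set $S$ of $H$. This holds if the action is acylindrical and non-elementary and every $S^M$ contains a hyperbolic element.
\item $H$ is {\it of linear type} if it is linear over some field and has no infinite solvable normal subgroup.
\end{enumerate}
\end{definition}

Our main theorem allows both types, and products of them.

\begin{thm}[Well-orderedness]\label{main}
Let $G$ be a finitely generated, equationally Noetherian group. Suppose that a finite index subgroup $G_0$ has epimorphisms $\pi_i:G_0\to H_i$, $1\le i\le k$, such that $\bigcap_i\ker\pi_i$ is finite and each $H_i$ is of hyperbolic type or of linear type. Then $\xi(G)$ is well-ordered.
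\end{thm}

Fujiwara's theorem is the case where $k=1$ and $G=G_0=H_1$ is of hyperbolic type. Linear groups are equationally Noetherian \cite{BMR}, so the theorem also covers every group of linear type. For linear groups we may even vary the group and the field.

\begin{thm}[Uniform well-orderedness]\label{uniform}
Let $d\ge2$. Let $\Xi_d$ be the union of the sets $\xi(G)$ over all fields $K$ and all finitely generated groups $G<GL_d(K)$ with no infinite unipotent normal subgroup. Then $\Xi_d$ is well-ordered, and its order type is $\omega^\omega$.
\end{thm}

The hypothesis holds for every completely reducible group. It cannot be dropped, see Example \ref{pisot}. We give two applications. The first makes no assumption on $S^M$, and it includes the conjecture of Fujiwara and Sela for linear hyperbolic groups.

\begin{thm}[Section \ref{sec.ah}]\label{ah}
If $G$ is finitely generated, linear and acylindrically hyperbolic, then $\xi(G)$ is well-ordered, of order type $\omega^\omega$.
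\end{thm}

\begin{thm}[Section \ref{sec.lattice}]\label{lattice}
Fix a connected semisimple Lie group with finite center. The union of the sets $\xi(G)$ over all its lattices $G$ is well-ordered.
\end{thm}

For a single lattice in a simple Lie group of rank one, this is \cite[Theorem 1.3]{F}. Kerr \cite{K} and Fioravanti--Kerr \cite{FK} obtained well-orderedness for subgroups of right-angled Artin groups and of graph products that satisfy an irreducibility condition, by verifying Fujiwara's hypothesis. To our knowledge well-orderedness was not known for $SL_3(\Z)$, or for a product of two non-abelian free groups. For groups of these kinds the earlier results concern uniform exponential growth, see \cite{EMO,Br,WY}. Acylindrical hyperbolicity by itself does not imply even that, by Sauer and Schesler \cite{SS}.

We keep the plan of \cite{FS} and \cite{F}: bound the number of generators, pass to a limit group, and show that the growth rate is continuous. The main work is a new proof of continuity, which uses many length functions at once. For a linear group these come from the absolute values of the field, and the deep input is Breuillard's height gap theorem \cite{Br}. Statements of \cite{F} and \cite{Br} are numbered as in the arXiv versions.

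\subsection{Acylindrical actions and WPD elements}\label{sec.wpd}

Let $H$ act isometrically on a geodesic $\delta$-hyperbolic space $X$, with $\delta>0$. An element $g$ is {\it hyperbolic} if $\lambda(g)=\lim_{j} d_X(p,g^jp)/j$ is positive. It then has an {\it axis} $\gamma$. This is a quasi-geodesic between its two fixed points at infinity, whose subpaths are within Hausdorff distance $10\delta$ of geodesics. The stabilizer of this pair of points is denoted by $E(g)$.

Given a function $D$, a hyperbolic element $g$ is {\it $D$-WPD} \cite[Definition 2.1]{F} if, for all $\epsilon>0$ and all $p,q\in\gamma$ with $d_X(p,q)\ge D(\epsilon)\lambda(g)$, at most $D(\epsilon)$ elements of $H$ move both $p$ and $q$ by at most $\epsilon$. This property passes to positive powers of $g$. In an acylindrical action, one function $D$ works for all hyperbolic elements \cite[Lemma 2.3]{F}.

\subsection{Limit groups and equational Noetherianity}\label{sec.limit}

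Fix a non-principal ultrafilter on $\mathbb N$. The words ``almost all $n$'', and all limits in $n$, refer to it. A choice among finitely many possibilities is constant for almost all $n$, and we use this freely. A sequence of homomorphisms $\phi_n:\Gamma\to G_n$ induces a homomorphism $\phi_\infty$ to the ultraproduct of the $G_n$. Its image is the {\it limit group}.

A group $G$ is {\it equationally Noetherian} if every system of equations $w(x_1,\dots,x_\ell)=1$ has the same solutions in $G^\ell$ as some finite subsystem. Let $\F$ be a free group of finite rank, and $\phi_n:\F\to G$ homomorphisms to such a group. Applying the definition to the system $\ker\phi_\infty$, we see that almost all $\phi_n$ factor through $\phi_\infty$.

The letter $\G$ denotes a simple Chevalley group scheme of adjoint type, embedded in a special linear group over $\Z$. The fields $K_n$ are algebraically closed, of any characteristics, and $K_\infty$ is their ultraproduct. {\it Dense} means Zariski dense. A subgroup of $\G(K_n)$ is {\it non-degenerate} if it is infinite and, when $K_n$ has characteristic zero, not virtually solvable.

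\begin{definition}[tame sequences]\label{tame}
A sequence of homomorphisms $\psi_n$ defined on a finitely generated group $\Gamma$ is {\it tame} if one of the following holds.
\begin{enumerate}
\item[(H)] The $\psi_n$ take values in a group $H$ acting on a geodesic hyperbolic space. There are $g_0\in\Gamma$ and $D$ such that, for almost all $n$, $\psi_n(g_0)$ is $D$-WPD and $\psi_n(\Gamma)$ is not virtually cyclic.
\item[(L)] $\psi_n$ takes values in $\G(K_n)$. The group $\psi_\infty(\Gamma)$ is dense in $\G(K_\infty)$, and $\psi_n(\Gamma)$ is non-degenerate for almost all $n$.
\end{enumerate}
\end{definition}

\begin{thm}[Continuity]\label{cont}
Let $\F$ be a free group of finite rank with a generating set $S$, let $\Gamma<\F$ have finite index, and let $\phi_n:\F\to G_n$ be epimorphisms with limit group $L$. Suppose that there are homomorphisms $\pi_{1,n},\dots,\pi_{k,n}$ defined on $\phi_n(\Gamma)$ such that each sequence $\psi_{i,n}=\pi_{i,n}\circ\phi_n|_\Gamma$ is tame, and $|\bigcap_i\ker\pi_{i,n}|\le N$ for a constant $N$. Then
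$$\lim_n e(G_n,\phi_n(S))=e(L,\phi_\infty(S)).$$
\end{thm}

This extends \cite[Proposition 2.3]{FS} and \cite[Proposition 3.2]{F}. For Coxeter generating sets, continuity was proved by Yukita \cite{Y}. We use Theorem \ref{cont} in Sections \ref{sec.lower} and \ref{sec.well}, and prove it independently in Section \ref{sec.cont}.

The following example shows why Theorem \ref{uniform} needs a hypothesis. See \cite{BV} for much more on the growth of such groups.

\begin{example}\label{pisot}
Let $\lambda\in(1,2)$ be a Pisot number. Let $S$ consist of the affine maps $x\mapsto\lambda x$, $x\mapsto\lambda x+1$ and their inverses, and let $G=\langle S\rangle<GL_2(\R)$. The translation parts of the positive words of length $r$ run from $0$ to $(\lambda^r-1)/(\lambda-1)$ with gaps at most $1$. So $e(G,S)\ge\lambda$.

Conversely, an element of $S^r$ has the form $x\mapsto\lambda^jx+\lambda^{i}z$, where $|i|,|j|\le r$, $z\in\Z[\lambda]$, $|z|\le r\lambda^r$, and the other conjugates of $z$ have modulus at most $r$. Counting lattice points gives $|S^r|\le r^{O(1)}\lambda^r$. Hence $e(G,S)=\lambda$. But there is a sequence of Pisot numbers that decreases to the golden ratio, namely the largest real roots of $x^j(x^2-x-1)-1$, see \cite{Pi}.
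\end{example}

\section{Lower bound of a growth rate}\label{sec.lower}

\subsection{Linear groups}

We refer to \cite{Sp,St} for the standard facts on algebraic groups. We also quote three results of Breuillard.

\begin{thm}[{\cite[Corollaries 1.7, 1.5 and Proposition 1.8]{Br}}]\label{gap}
For every $d$ there are $N$ and $\epsilon_0>0$ such that the following hold for every algebraically closed field $K$ and every finite symmetric set $T\subset GL_d(K)$.
\begin{enumerate}
\item If $K=\overline\Q$ and $\langle T\rangle$ is not virtually solvable, then some element of $T^N$ has an eigenvalue of absolute logarithmic Weil height greater than $\epsilon_0$.
\item If $\langle T\rangle$ is infinite, then $T^N$ contains an element of infinite order.
\item If $K$ has characteristic zero and $\langle T\rangle$ is dense in a connected semisimple group, then two elements of $T^N$ generate a dense subgroup of that group.
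\end{enumerate}
\end{thm}

Let $K$ be algebraically closed and $H<GL_d(K)$ finitely generated. Let $\mathbf H^\circ$ be the identity component of its closure, and $H^\circ=H\cap\mathbf H^\circ$. Let $\A$ be the adjoint group of the quotient of $\mathbf H^\circ$ by its radical. It is a product of groups $\G$, and $\dim\A\le d^2$. Conjugation gives a homomorphism
$$\alpha:H\to\Aut(\A)(K).$$
Here $\Aut(\A)$ is the semidirect product of $\A$ with the finite group of symmetries of its Dynkin diagram, an affine group scheme of finite type over $\Z$. The group $\alpha(H^\circ)$ is dense in $\A(K)$. The normal subgroup $H^\circ\cap\ker\alpha$ of $H$ is solvable, so it is finite if $H$ is of linear type.

\begin{lemma}[adjoint quotient]\label{adjoint}
If $H$ has no infinite unipotent normal subgroup, then $e(H,S)=e(\alpha(H),\alpha(S))$ for every generating set $S$.
\end{lemma}

\begin{proof}
$H$ meets the unipotent radical of $\mathbf H^\circ$ in a finite group. A connected reductive group maps with finite kernel to the product of its adjoint group and a torus. Hence $H^\circ$ has a homomorphism to an abelian group which is finite-to-one on $H^\circ\cap\ker\alpha$. Since $H^\circ$ has finite index in $H$, it is finitely generated and undistorted. So $|S^r\cap H^\circ\cap\ker\alpha|$ is bounded by a polynomial in $r$. The lemma follows from
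$$|\alpha(S)^r|\le|S^r|\le[H:H^\circ]\,|\alpha(S)^r|\,|S^{2r}\cap H^\circ\cap\ker\alpha|.$$
\end{proof}

\begin{lemma}[density in the limit]\label{dense}
If the finite sets $S_n\subset\A(K_n)$ generate dense subgroups, then their ultraproduct generates a dense subgroup of $\A(K_\infty)$. In particular, a sequence $\psi_n:\Gamma\to\G(K_n)$ with dense images is tame.
\end{lemma}

\begin{proof}
Otherwise the ultraproduct lies in a proper closed subgroup, defined by finitely many polynomials. That their zero set is a proper subgroup is a first order property of the coefficients. By {\L}o\'s's theorem, almost all $S_n$ lie in proper closed subgroups, a contradiction.
\end{proof}

\subsection{Generating sets with many elements}

For a group $H$ of hyperbolic type, Fujiwara \cite[Proposition 2.10]{F}, following \cite{AL}, found $A>0$ such that every generating set $S$ satisfies
\begin{equation}\label{hypbound}
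e(H,S)\ge A|S|^A.
\end{equation}
We need a substitute for linear groups.

\begin{prop}[Lower bound of growth]\label{proper}
Let $S_n$ generate a dense subgroup $H_n$ of $\G(K_n)$. If $\lim_n|S_n|=\infty$, then $\lim_n e(H_n,S_n)=\infty$.
\end{prop}

\begin{proof}
Let $\Sigma\subset\G(K_\infty)$ be the ultraproduct of the sets $S_n\cup\{1\}$. It is infinite, so the dimensions of the closures $\overline{\Sigma^j}$ are positive. They are non-decreasing in $j$, and eventually equal to some $t$. Translating a component of dimension $t$ and increasing $j$, we find an irreducible closed set $Z\subset\overline{\Sigma^j}$ of dimension $t$ with $1\in Z$.

For $s\in\Sigma$, the closure of $ZsZ^{-1}s^{-1}$ is irreducible, contains $Z$, and lies in $\overline{\Sigma^{2j+2}}$. So it equals $Z$. Thus $Z$ is a subgroup normalized by $\Sigma$. By Lemma \ref{dense} it is normal, so $Z=\G$. We have shown that $\Sigma^j$ is dense.

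Let $\ell\ge2$. The field $K_\infty$ is uncountable, so $\G(K_\infty)$ contains a free group of rank $\ell$. Hence every non-trivial relation defines a proper closed subset of the irreducible variety $\G^\ell$, and any finitely many of these subsets are avoided by some $\ell$-tuple from $\Sigma^j$. For each $n$, choose an $\ell$-tuple from $S_n^j$ whose shortest relation is as long as possible. The limit tuple then generates a free group of rank $\ell$.

Add to this tuple finitely many elements of $\Sigma$, so that the closure of the group they generate has the largest possible dimension. The identity component of this closure is non-trivial, and it is normalized by every element of $\Sigma$ by maximality. So it is $\G$. Finally, by Theorem \ref{gap}(2),(3), add two elements of $S_n^N$ that generate a non-degenerate group.

We obtain a tame sequence $\F\to\G(K_n)$ which sends a basis of $\F$ into $S_n^J$, where $J=\max\{j,N\}$. Theorem \ref{cont}, with $\Gamma=\F$ and $k=1$, gives
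$$\lim_n e(H_n,S_n)^J\ge2\ell-1.$$
Since $J$ does not depend on $\ell$, the proposition follows.
\end{proof}

\begin{lemma}[passing to a factor]\label{factor}
Let $[G:G_0]\le N$, and let $\pi_i:G_0\to H_i$, $1\le i\le k$, be epimorphisms with $|\bigcap_i\ker\pi_i|\le N$. For a generating set $S$ of $G$, put $T=S^{2N}\cap G_0$. Then $\pi_i(T)$ generates $H_i$, and
$$e(H_i,\pi_i(T))\le e(G,S)^{2N},\qquad \prod_i|\pi_i(T)|\ge|S|/N^2.$$
\end{lemma}

\begin{proof}
There are coset representatives of length less than $N$, so $T$ contains the Schreier generators of $G_0$. The first inequality follows from $T\subset S^{2N}$. Some coset of $G_0$ contains at least $|S|/N$ elements of $S$, so $|T|\ge|S|/N$. This gives the second inequality.
\end{proof}

\section{Well-orderedness}\label{sec.well}

\subsection{Main theorem}

\begin{prop}\label{fixed}
Let $G$ satisfy the assumptions of Theorem \ref{main}, except possibly equational Noetherianity.
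\begin{enumerate}
\item If $S_n$ generate $G$ and $\lim_n|S_n|=\infty$, then $\lim_n e(G,S_n)=\infty$.
\item The conclusion of Theorem \ref{cont} holds for every sequence of epimorphisms $\phi_n:\F\to G$.
\end{enumerate}
\end{prop}

\begin{proof}
If $H_i$ is of linear type, then $\alpha$ maps $H_i^\circ$ onto dense subgroups of the simple factors of $\A$, and the common kernel of these maps is finite.

(1) By Lemma \ref{factor}, it suffices to prove the statement for each $H_i$. For the hyperbolic type it follows from (\ref{hypbound}). For the linear type, use Lemma \ref{factor} once more, and then Proposition \ref{proper}.

(2) Let $G_1<G_0$ be the intersection of the groups $\pi_i^{-1}(H_i^\circ)$ over the factors of linear type. It has finite index in $G$. Since $\F$ has finitely many subgroups of each index, $\Gamma=\phi_n^{-1}(G_1)$ is constant for almost all $n$. On $G_1$, consider the maps $\pi_i$ to the factors of hyperbolic type, and the maps to the simple groups above. Their common kernel is finite. The maps to the simple groups have dense images, so they give tame sequences by Lemma \ref{dense}.

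Let $H_i$ be of hyperbolic type. The group $\pi_i(G_1)$ has finite index in $H_i$, so it is not virtually cyclic. Apply the definition of hyperbolic type to the generating set of $H_i$ that Lemma \ref{factor} produces from $\phi_n(S)$. We get a word of bounded length in $\phi_n^{-1}(G_0)$ whose image in $H_i$ is $D$-WPD. A bounded power of this word lies in $\Gamma$, and is constant for almost all $n$. So this sequence is tame as well, and Theorem \ref{cont} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $e(G,S_n)$ is strictly decreasing. By Proposition \ref{fixed}(1), $|S_n|$ is constant for almost all $n$. So we can write $S_n=\phi_n(S)$ for epimorphisms $\phi_n:\F\to G$. Almost all $\phi_n$ factor through the limit group $L$, and for these
$$e(G,S_n)\le e(L,\phi_\infty(S)).$$
By Proposition \ref{fixed}(2), the right hand side is the limit of the sequence. But the limit of a strictly decreasing sequence is smaller than all its terms.
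\end{proof}

\subsection{The uniform version}

\begin{proof}[Proof of Theorem \ref{uniform}]
We may assume that the fields are algebraically closed. Call a subgroup $G<\Aut(\A)(K)$ {\it full} if $G\cap\A(K)$ is dense in $\A(K)$. By Lemma \ref{adjoint}, every element of $\Xi_d$ is a growth rate of a full subgroup, for one of finitely many $\A$. The trivial group $\A$ contributes only the number $1$.

Fix a non-trivial $\A$ and a number $R$. Apply Lemma \ref{factor} to the projections of $G\cap\A(K)$ to the simple factors, and then Proposition \ref{proper}. This gives $\ell$, independent of $K$, such that $|S|\le\ell$ whenever $G$ is full and $e(G,S)\le R$.

Let $\mathcal O$ be the coordinate ring of $\Aut(\A)^\ell$ over $\Z$. It is Noetherian, of finite Krull dimension $t$. An $\ell$-tuple in $\Aut(\A)(K)$ is a ring homomorphism $\mathcal O\to K$, whose kernel is a prime ideal $\mathfrak p$. A word is trivial on the tuple if and only if $\mathfrak p$ contains a certain ideal, which depends only on the word. Hence the growth rate of the tuple depends only on $\mathfrak p$, and does not increase when $\mathfrak p$ is enlarged. Let $E_j$ be the set of growth rates of the $\ell$-tuples that generate full subgroups and have $\dim\mathcal O/\mathfrak p\ge j$.

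Take a sequence of such tuples, over fields $K_n$, with primes $\mathfrak p_n$ and pairwise distinct growth rates $e_n\in E_j$. The limit tuple over $K_\infty$ generates a full subgroup by Lemma \ref{dense}. Let $\mathfrak p$ be its prime and $e_\infty$ its growth rate. Theorem \ref{cont}, applied to the preimage $\Gamma$ of $\A(K_n)$ and the projections to the simple factors, gives $\lim_n e_n=e_\infty$.

Since $\mathfrak p$ is finitely generated, $\mathfrak p\subset\mathfrak p_n$ for almost all $n$. Thus $e_n\le e_\infty$ for almost all $n$, and the sequence is not decreasing. Moreover $e_n\ne e_\infty$, and hence $\mathfrak p\ne\mathfrak p_n$, for almost all $n$. So $e_\infty\in E_{j+1}$.

It follows that $E_0$ is well-ordered and closed in $\R$, and that its $(t+1)$-st derived set is empty. Taking the union over the finitely many $\A$, we see that $\Xi_d\cap[1,R]$ lies in a closed well-ordered set of which some finite derived set is empty. Such a set is homeomorphic to its order type, which is therefore less than $\omega^\omega$. Since $R$ is arbitrary, $\Xi_d$ is well-ordered, of order type at most $\omega^\omega$.

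On the other hand, the free group $F_2$ embeds in $GL_d(\Q)$, and $\xi(F_2)$ has order type $\omega^\omega$ by \cite{FS}.
\end{proof}

\section{Continuity of the growth rate}\label{sec.cont}

We prove Theorem \ref{cont}, and begin with the idea. We want to show that multiplication by a ball of radius about $r$ enlarges a finite subset of $G_n$ by a factor of about $e(L,\phi_\infty(S))^r$. So we must recover $a$ from a product $auy$, where $a$ lies in the ball and $y$ is arbitrary. The auxiliary element $u$ is a {\it separator}, an idea of \cite{FS}.

In \cite{FS} and \cite{F} the separators have bounded length, and a counting argument in a tree excludes the case that one candidate for $a$ is much longer than another. We have no tree, and an element has many lengths. Instead we restrict $a$ to a large set on which all the lengths are nearly constant (Lemma \ref{concentration}). We also allow separators whose length is a small multiple of $r$. Then the estimates only need to hold on average over the lengths.

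\subsection{Gauges}

Let $\Gamma$ be a finitely generated group with a word length $|\cdot|$, and $\psi_n:\Gamma\to H_n$ epimorphisms. An element of $\Gamma$ that occurs in a formula about $H_n$ stands for its image. Suppose that for each $n$ we have a measure space $(V_n,\mu_n)$ and maps $\kappa,\beta:H_n\to L^1(V_n,\mu_n)$ such that, pointwise on $V_n$,
\begin{equation}\label{axioms}
0\le\kappa(ab)\le\kappa(a)+\kappa(b),\qquad \beta(ay)\le\kappa(a)+\beta(y).
\end{equation}
Put
\begin{gather*}
\|a\|_n=\int\kappa(a),\qquad \dist_n(a,a')=\int|\kappa(a)-\kappa(a')|,\\
\Delta_n(a,y)=\int\big(\kappa(a)+\beta(y)-\beta(ay)\big).
\end{gather*}
The last integrand measures the cancellation in the product $ay$. It lies between $0$ and $\kappa(a)+\kappa(a^{-1})$. We call these data a {\it system of lengths} if $\|g\|:=\lim_n\|g\|_n$ is finite for every $g\in\Gamma$. Note that $\|g\|$ depends only on $\psi_\infty(g)$.

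\begin{definition}[gauges]
A system of lengths is a {\it gauge} if it has the following three properties.
\begin{enumerate}
\item[(A)] {\it Alignment.} For every $\epsilon>0$ there are a non-empty finite family $\FF$ in $\Gamma$ and a constant $C$ such that, for almost all $n$ and all $a,y\in H_n$,
$$\frac1{|\FF|}\sum_{f\in\FF}\Delta_n(af,y)\le\epsilon\big(\|a\|_n+\|a^{-1}\|_n\big)+C.$$
\item[(R)] {\it Rigidity.} There is $C$ such that, for almost all $n$, every equality $ay=a'y'$ in $H_n$ implies
$$\|a^{-1}a'\|_n\le C\big(\dist_n(a,a')+\Delta_n(a,y)+\Delta_n(a',y')+1\big).$$
\item[(S)] {\it Separation.} There is $C$ such that, for every large integer $m$, some $u\in\Gamma$ with $|u|\le Cm$ satisfies
$$\big|\{\psi_\infty(c)\mid c\in\Gamma,\ \|c\|\le m,\ \|u^{-1}cu\|\le m\}\big|\le C.$$
\end{enumerate}
\end{definition}

The use of a finite family to prevent cancellation goes back to Abels, Margulis and Soifer \cite{AMS}. Compare also the Schottky sets in \cite{Go}.

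The {\it sum} of finitely many systems of lengths is defined on the disjoint union of their measure spaces, so that $\|\cdot\|_n$, $\dist_n$ and $\Delta_n$ add up.

\begin{lemma}[sums]\label{sum}
Each of the properties (A) and (R) passes to sums.
\end{lemma}

\begin{proof}
For (R), add the inequalities. For (A), let $\FF_1,\FF_2$ be families for two systems and the same $\epsilon$. We use the family of all products $f_1f_2$, indexed by $\FF_1\times\FF_2$. In the second system, average over $f_2$, with $af_1$ in place of $a$. In the first system, (\ref{axioms}) gives
$$\Delta_n(af_1f_2,y)\le\Delta_n(af_1,f_2y)+\|f_2\|_n+\|f_2^{-1}\|_n,$$
and we average over $f_1$. In both cases only the additive constant changes.
\end{proof}

We postpone the proof of the next proposition to Sections \ref{sec.hyp} and \ref{sec.lin}.

\begin{prop}\label{gauge}
A tame sequence, regarded as a sequence of epimorphisms onto its images, has a gauge.
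\end{prop}

\subsection{Elements with nearly equal lengths}

We now work in the setting of Theorem \ref{cont}. Pull back the gauges of the $k$ tame sequences to $\phi_n(\Gamma)$, and take their sum. This system of lengths satisfies (A) and (R). From here on $|\cdot|$ is the word length in $(\F,S)$, which on $\Gamma$ is bi-Lipschitz equivalent to a word length of $\Gamma$. Put
$$\sigma=\log e(L,\phi_\infty(S)).$$

\begin{lemma}[concentration]\label{concentration}
For every $\epsilon>0$, there are arbitrarily large $r$ and finite sets $A\subset\Gamma$ such that:
\begin{enumerate}
\item $|a|\le(1+\epsilon)r$ for all $a\in A$;
\item $\phi_\infty$ is injective on $A$, and $|A|\ge \exp((\sigma-\epsilon)r)$;
\item $\lim_n\dist_n(a,a')\le\epsilon r$ for all $a,a'\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal R\ni1$ be a set of representatives for $\Gamma\backslash\F$, and put
$$W_r=\phi_\infty(\Gamma\cap\mathcal RS^r\mathcal R^{-1}).$$
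Inserting a coset representative and its inverse shows that $W_{r+r'}\subset W_rW_{r'}$. Also $|W_r|\ge|\phi_\infty(S^r)|/|\mathcal R|\ge\exp(\sigma r)/|\mathcal R|$.

Choose $\theta>0$ such that $\theta\|a\|\le\epsilon/2$ on $W_1$. Then $\theta\|a\|\le\epsilon r/2$ on $W_r$. The numbers
$$Z_r=\sum_{a\in W_r}\exp(\theta\|a\|)$$
satisfy $Z_{r+r'}\le Z_rZ_{r'}$. So $P=\lim_r\frac1r\log Z_r$ exists, $Z_r\ge\exp(Pr)$ for all $r$, and $P\ge\sigma$. Fix $r_0$ with $Z_{r_0}\le\exp((P+\theta\epsilon/4)r_0)$, and let $r=qr_0$ with $q$ large.

For each $a\in W_r$ fix a factorization $a=a_1\cdots a_q$ with $a_j\in W_{r_0}$. Call $a$ {\it good} if $\|a\|\ge\sum_j\|a_j\|-\epsilon r/2$. The other elements contribute to $Z_r$ at most
$$\exp(-\theta\epsilon r/2)\,Z_{r_0}^q\le\exp(Pr-\theta\epsilon r/4)\le Z_r/2.$$
So the good elements contribute at least $\frac12\exp(\sigma r)$, and there are at least $\frac12\exp((\sigma-\epsilon/2)r)$ of them.

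The unordered list $a_1,\dots,a_q$ takes at most $(q+1)^{|W_{r_0}|}$ values. Hence, for large $q$, at least $\exp((\sigma-\epsilon)r)$ good elements share the same list. Let $A$ consist of one lift to $\Gamma\cap\mathcal RS^r\mathcal R^{-1}$ of each of them. Then (1) and (2) hold.

Lift the members of the common list to $\Gamma$, and put $\Psi=\sum_j\kappa(a_j)\in L^1(V_n)$. For $a\in A$ and almost all $n$, we have $\kappa(a)\le\Psi$ pointwise. Since $a$ is good, $\lim_n\int(\Psi-\kappa(a))\le\epsilon r/2$. The triangle inequality gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{cont}}

For each $r$ we have $|\phi_n(S^r)|=|\phi_\infty(S^r)|$ for almost all $n$. Since the growth rate is an infimum, $\lim_n\log e(G_n,\phi_n(S))\le\sigma$. We prove the opposite inequality.

{\it Choice of the constants.} Let $C\ge1$ work in (R) for the sum and in (S) for each of the $k$ gauges, and satisfy $\|g\|\le C|g|$ on $\Gamma$. Put $C_1=(2k+5)C$, and fix $0<\epsilon<1/(2CC_1)$. Let $\FF$ be given by (A) for $\epsilon/(10C)$. Take $r$ and $A$ from Lemma \ref{concentration}, with $r$ large in terms of the previous choices.

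Put $m=\lceil C_1\epsilon r\rceil$, and let $u_j$ be the element given by (S) for the $j$-th gauge and this $m$. Then $|u_j|\le Cm\le r$. Finally we choose $n$. We shall impose finitely many conditions on $n$, each of which holds for almost all $n$. The first is the following consequence of (A): for every $g\in\Gamma$ with $|g|\le2r$ and every $y\in\phi_n(\Gamma)$, some $f\in\FF$ satisfies $\Delta_n(gf,y)\le\epsilon r$.

{\it The map $\Phi$.} Given $a\in A$ and $y\in\phi_n(\Gamma)$, put $u_0=a$ and $y_k=y$. For $j=k,k-1,\dots,0$ in turn, choose $f_j\in\FF$ with $\Delta_n(u_jf_j,y_j)\le\epsilon r$, and put $y_{j-1}=u_jf_jy_j$. Thus
$$y_{-1}=af_0u_1f_1\cdots u_kf_k\,y.$$
Define $\Phi(a,y)=(y_{-1},f_0,\dots,f_k)$.

{\it Claim.} Every fiber of $\Phi$ has at most $NC^k$ elements.

For $0\le j\le k$, put $p_j=u_0f_0\cdots u_jf_j$ and $\Psi_j=\sum_{i\le j}\kappa(u_if_i)$. Then $p_jy_j=y_{-1}$, and pointwise
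$$\beta(y_{-1})-\beta(y_j)\le\kappa(p_j)\le\Psi_j.$$
The difference of the outer terms has integral $\sum_{i\le j}\Delta_n(u_if_i,y_i)$. Therefore
\begin{equation}\label{chain}
\Delta_n(p_j,y_j)+\int|\Psi_j-\kappa(p_j)|\le(k+1)\epsilon r.
\end{equation}

Suppose that $\Phi(a',y')=\Phi(a,y)$, and mark with primes the objects attached to $(a',y')$. Since $|\kappa(af_0)-\kappa(a)|\le\kappa(f_0)+\kappa(f_0^{-1})$ and $r$ is large, Lemma \ref{concentration}(3) gives
$$\int|\Psi_j-\Psi_j'|=\dist_n(af_0,a'f_0)\le2\epsilon r.$$
Put $c_j=p_j^{-1}p_j'\in\Gamma$. By (\ref{chain}) and (R), applied to $p_jy_j=p_j'y_j'$,
$$\|c_j\|_n\le C\big((2k+4)\epsilon r+1\big).$$
For $1\le j\le k$ we have $u_j^{-1}c_{j-1}u_j=f_jc_jf_j^{-1}$. As $r$ is large, it follows that
$$\|c_{j-1}\|_n\le m-1,\qquad\|u_j^{-1}c_{j-1}u_j\|_n\le m-1.$$
The elements of $\Gamma$ that can occur here lie in a finite set which does not depend on $n$, $y$ or $y'$. We require that $\|\cdot\|_n$ and $\|\cdot\|$ differ by at most $1$ on this set.

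Now (S) leaves at most $C$ possibilities for $\psi_{j,\infty}(c_{j-1})$. The element $c_{j-1}$ is the conjugate of $a^{-1}a'$ by $f_0u_1\cdots u_{j-1}f_{j-1}$, which is determined by the value of $\Phi$. So, with $(a,y)$ fixed, the tuple $(\psi_{j,\infty}(a'))_{1\le j\le k}$ takes at most $C^k$ values. The map $\phi_\infty(\Gamma)\to\prod_j\psi_{j,\infty}(\Gamma)$ has kernel of order at most $N$, and $\phi_\infty$ is injective on $A$. Hence there are at most $NC^k$ choices for $a'$, and each determines $y'$. This proves the claim.

{\it Counting.} The words $af_0u_1\cdots u_kf_k$ have length at most $R=\lfloor(1+C_2\epsilon)r\rfloor$, where $C_2=kCC_1+2$. Put $B_q=\phi_n(\Gamma\cap S^{qR})$. Then $\Phi$ maps $A\times B_q$ into $B_{q+1}\times\FF^{k+1}$. By the claim, for every $q\ge0$,
$$|B_{q+1}|\ge\frac{|A|}{NC^k|\FF|^{k+1}}\,|B_q|\ge\exp((\sigma-2\epsilon)r)\,|B_q|.$$
Thus $\log e(G_n,\phi_n(S))\ge(\sigma-2\epsilon)/(1+C_2\epsilon)$ for almost all $n$. Since $C_2$ does not depend on $\epsilon$, the theorem follows. \qed

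\subsection{Separators on a hyperbolic space}\label{sec.hyp}

We prove Proposition \ref{gauge} in the case (H). We use two standard properties of a nearest point projection $\pi$ to an axis $\gamma$, with $C$ depending only on $\delta$. A geodesic from $p$ to a point of $\gamma$ passes within $C$ of $\pi(p)$. If $d_X(\pi(p),\pi(q))\ge C$, then $[p,q]$ passes within $C$ of every point of $\gamma$ between $\pi(p)$ and $\pi(q)$.

For a finite symmetric set $T\subset H$, put $\disp(T)=\inf_p\max_{s\in T}d_X(p,sp)$. We quote the following facts.

\begin{lemma}[{\cite[Section 2]{F}}]\label{facts}
There is $C=C(\delta,D)$ such that the following hold, where $g$ is any $D$-WPD element with axis $\gamma$, and $x\notin E(g)$.
\begin{enumerate}
\item $\lambda(g)\ge1/C$.
\item The projection of $x\gamma$ to $\gamma$ has diameter at most $C\lambda(g)$.
\item $E(g)$ is virtually cyclic, and $|E(g)\cap E(xgx^{-1})|\le C$.
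\item If $\disp(T)\ge C$, then some $z\in T^2$ has $\lambda(z)\ge\disp(T)/2$.
\end{enumerate}
Moreover, a hyperbolic element that satisfies the WPD condition for $\epsilon=100\delta$ with a constant $D_0$ is $D'$-WPD, where $D'$ depends only on $\delta$ and $D_0$.
\end{lemma}

These are, in order, Lemma 2.2, Lemma 2.5, Proposition 2.6 with the discussion after it, Lemma 2.7 and Lemma 2.4 of \cite{F}. Item (2) is stated there for the overlap of $x\gamma$ with the $50\delta$-neighborhood of $\gamma$, which is equivalent up to the constant.

\begin{lemma}[a long WPD element]\label{long}
If $T^M$ contains a $D$-WPD element $g_0$, then $T^C$ contains a $D'$-WPD element $g$ with $\lambda(g)\ge(\disp(T)+1)/C$. Here $C$ and $D'$ depend only on $\delta$, $D$ and $M$.
\end{lemma}

\begin{proof}
Put $\lambda_0=\lambda(g_0)$. If $\disp(T)\le C$, take $g=g_0$. Otherwise let $z$ be as in Lemma \ref{facts}(4). If the action is acylindrical, $g=z$ works. In general, take $g=g_0$ if $\lambda(z)\le\lambda_0$. If $\lambda(z)>\lambda_0$ and $z\in E(g_0)$, take $g=z$, whose axis is uniformly close to the axis $\gamma$ of $g_0$. So assume that $z\notin E(g_0)$.

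Let $P_\pm$ be the set of points whose projection to $\gamma$ is within $C$ of $\pi(z^{\pm1}\gamma)$. If $p\notin P_-$, then a shortest path from $p$ to $z^{-1}\gamma$ passes near $\gamma$. So it ends near the projection of $\gamma$ to $z^{-1}\gamma$, which means that $zp\in P_+$. By symmetry, $z^{\pm1}(X\setminus P_\mp)\subset P_\pm$ for a suitable $C$.

Let $Q$ be an integer which is large in terms of $\delta$ and $D$. The sets $\pi(P_\pm)$ have diameter at most $C\lambda_0$. So for $t=0$ or for $t=Q$, the projections of $P_+$ and of $P'_-=g_0^{-t}P_-$ are at least $Q\lambda_0/3$ apart. Put $g=zg_0^t$. Then $g(X\setminus P'_-)\subset P_+$ and $g^{-1}(X\setminus P_+)\subset P'_-$.

Let $p\in\gamma$ be midway between the two projections. Let $I\subset\gamma$ be a segment centered at $p$ whose ends are $Q\lambda_0/4$ apart. For $i,j\ge1$ we have $g^jp\in P_+$ and $g^{-i}p\in P'_-$. So $[g^{-i}p,g^jp]$ passes uniformly close to every point of $I$. By induction on $i$, this gives $\lambda(g)\ge d_X(p,gp)-C$. Also
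$$d_X(p,gp)\ge\max\{Q\lambda_0/8,\ \lambda(z)-Q\lambda_0-C\}.$$
Hence $\lambda(g)\ge\max\{Q\lambda_0/16,\lambda(z)/20\}$ for large $Q$.

Letting $i,j\to\infty$, we see that $I$ is uniformly close to the axis of $g$. So a geodesic between two points of this axis at distance at least $10\lambda(g)$ passes close to all of some translate $g^jI$. An element that moves both points by at most $100\delta$ moves the ends of $g^jI$ by at most some $C'=C'(\delta)$. If $Q\ge4D(C')$, there are at most $D(C')$ such elements, since $g_0$ is $D$-WPD. The last assertion of Lemma \ref{facts} completes the proof.
\end{proof}

Let $T$ generate $\Gamma$, and put $T_n=\psi_n(T)$ and $w=\disp(T_n)+100\delta$. Choose $o\in X$ which is moved by at most $w$ by every element of $T_n$. Let $V_n$ be one point of mass one, and put
$$\kappa(a)=\beta(a)=\|a\|_n=d_X(o,ao)/w.$$
This is a system of lengths. The Gromov product $(a,b)=\frac12(\|a\|_n+\|b\|_n-\|a^{-1}b\|_n)$ satisfies $(a,c)\ge\min\{(a,b),(b,c)\}-1$, and $\Delta_n(a,y)=2(a^{-1},y)$.

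Take $g$ from Lemma \ref{long} for $T_n$, and let $\gamma$ now be its axis. Since $\psi_n(\Gamma)$ is not virtually cyclic, some $s\in T_n$ is not in $E(g)$. Put $h=sgs^{-1}$. For almost all $n$, the elements $g$ and $h$ are images of fixed elements of $\Gamma$. There is $C_0\ge1$, independent of $n$, with the following properties.
\begin{enumerate}
\item[(a)] $\|g^j\|_n,\|h^j\|_n\ge|j|/C_0$ and $(g^i,h^j)\le C_0$ for all $i,j\in\Z$.
\item[(b)] If $m\ge1$, $|j|\ge C_0m$ and $\|c\|_n,\|g^{-j}cg^j\|_n\le m$, then $c\in E(g)$. The same holds for $h$.
\item[(c)] $|E(g)\cap E(h)|\le C_0$.
\end{enumerate}
Indeed, $w/C\le\lambda(g)\le d_X(o,go)\le Cw$. So the points $g^io$ are within $Cw$ of $\gamma$, and the points $h^jo$ are within $Cw$ of $s\gamma$. By Lemma \ref{facts}(2), $\pi(h^jo)$ is within $Cw$ of $o$, which gives (a). In (b), $c\gamma$ passes within $Cmw$ of both $o$ and $g^jo$. So its projection to $\gamma$ has diameter at least $|j|\lambda(g)-Cmw$, and Lemma \ref{facts}(2) forces $c\in E(g)$ when $C_0$ is large. Finally (c) is Lemma \ref{facts}(3).

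{\it Property (R).} If $z=ay=a'y'$, then $(a,z)=\|a\|_n-\Delta_n(a,y)/2$, and similarly for $a'$. The inequality $(a,a')\ge\min\{(a,z),(z,a')\}-1$ gives
\begin{equation}\label{hypR}
\|a^{-1}a'\|_n\le\dist_n(a,a')+\Delta_n(a,y)+\Delta_n(a',y')+2.
\end{equation}

{\it Property (A).} Fix an integer $J\ge C_0(2C_0+3)$. Consider an alternating product of powers of $g$ and $h$ whose exponents have modulus at least $J$. By (a) and induction on the number of factors, its length is at least the sum of the lengths of its factors, minus $2C_0+2$ for each junction.

Given $q$, put $f_i=g^{iJ}h^{J'}g^{iJ}$ for $1\le i\le q$, where $J'\ge J$. Apply the last estimate to $f_i^{-1}f_j$ and $f_if_j^{-1}$ with $i\ne j$. It bounds $(f_i,f_j)$ and $(f_i^{-1},f_j^{-1})$ by a constant $B$ independent of $J'$ and $n$. Choose $J'$ so that $\|f_i\|_n\ge2B+4$ for all $i$.

Given $a$ and $y$, at most one $i$ has $(a^{-1},f_i)>B+1$, and at most one has $(f_i^{-1},y)>B+1$. For every other $i$,
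$$(f_i^{-1},(af_i)^{-1})=\|f_i\|_n-(a^{-1},f_i)\ge B+3,$$
so $((af_i)^{-1},y)\le B+2$, that is, $\Delta_n(af_i,y)\le2B+4$. For the exceptional indices, $\Delta_n(af_i,y)\le2\|a\|_n+2\|f_i\|_n$. This is (A) with $\epsilon=2/q$.

{\it Property (S).} Put $m'=6m+4C_0+2$, $j=\lceil C_0m'\rceil$ and $u=g^jh^j$. Suppose that $\|c\|,\|u^{-1}cu\|\le m$. For almost all $n$, the lengths $\|c\|_n$ and $\|u^{-1}cu\|_n$ are at most $2m$. Apply (\ref{hypR}) to
$$g^j\cdot h^j=(cg^j)\cdot(h^ju^{-1}c^{-1}u).$$
The first three terms on the right of (\ref{hypR}) are at most $2m$, $2C_0$ and $2C_0+4m$. So $c'=g^{-j}cg^j$ has $\|c'\|_n\le m'$. Since $g^jc'g^{-j}=c$ and $h^{-j}c'h^j=u^{-1}cu$, (b) shows that $\psi_n(c')\in E(g)\cap E(h)$ for almost all $n$. By (c), $\psi_\infty(c)$ takes at most $C_0$ values. \qed

\subsection{Separators in a linear group}\label{sec.lin}

We prove Proposition \ref{gauge} in the case (L). The use of highest weight representations to measure elements is standard, see \cite{Be}. Ultralimits of rescaled heights are studied systematically in \cite{BDHS}.

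Let $\mathbf B=\mathbf T\mathbf U$ be the standard Borel subgroup of $\G$. Let $\chi_1,\dots,\chi_b$ be characters of $\mathbf T$ that are positive multiples of the fundamental weights. Let $\rho_i:\G\to SL_{d_i}$ be the irreducible representation of highest weight $\chi_i$, over the algebraic closure of the prime field of $K_\infty$. We use a basis of weight vectors whose first member $x_i$ has weight $\chi_i$. Write $\rho=\rho_1$ and $d=d_1$. Since $\G$ is simple and adjoint, $\rho$ is injective on points.

{\it Step 1. The field of definition.} Let $\Bbbk\subset K_\infty$ be the algebraic closure of the field generated by the traces of $\rho\psi_\infty(\Gamma)$. We show that $\psi_\infty$ is conjugate under $\G(K_\infty)$ to a homomorphism into $\G(\Bbbk)$. This fact is well known, compare \cite{V}.

Let $Z$ be the set of homomorphisms $\psi':\Gamma\to\G(K_\infty)$ with $\tr\rho\psi'=\tr\rho\psi_\infty$. It is a closed set defined over $\Bbbk$. The representation $\rho\psi_\infty$ is absolutely irreducible, so each $\rho\psi'$ is conjugate to it in $GL_d(K_\infty)$. By density, the conjugating matrix normalizes $\rho(\G)$. Modulo scalars, $\rho(\G)$ has finite index in its normalizer. So $Z$ is a finite union of $\G$-conjugacy classes. The class of $\psi_\infty$ has the maximal possible dimension, $\dim\G$, and hence contains a non-empty open subset of $Z$. It therefore has a $\Bbbk$-point.

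Conjugating the $\psi_n$, we assume that $\psi_\infty(\Gamma)\subset\G(\Bbbk)$. Let $T$ generate $\Gamma$, and let $z_n$ be the vector of all matrix entries of $\psi_n(T)$. Replace $K_n$ by the algebraic closure of the field that these entries generate. The new $K_\infty$ still contains $\Bbbk$.

{\it Step 2. Heights.} Since $\psi_n(\Gamma)$ is infinite, $K_n$ is not algebraic over a finite field. So $K_n$ is the algebraic closure of a field $E_n$, where $E_n=\Q$, or $E_n=k_n(\tau)$ is a rational function field whose variable $\tau$ is an entry of $z_n$. Let $V_n$ be the set of absolute values of $K_n$ that extend the standard absolute values of $E_n$. In the second case these are trivial on $k_n$, and we normalize them so that $\log|\tau|_\infty=1$.

The set $V_n$ carries a measure $\nu_n$. The extensions of an absolute value $v$ of a finite extension $E/E_n$ have total mass $[E_v:(E_n)_v]/[E:E_n]$. The product formula says that $\int\log|x|_v\,d\nu_n=0$ for $x\ne0$, see \cite[Chapter 1]{BG}. We use the sup norm on vectors and the associated operator norm on matrices. Put
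$$\Lambda_n=\max\Big\{1,\int\log^+\|z_n\|_v\,d\nu_n\Big\},\qquad\mu_n=\nu_n/\Lambda_n.$$
For a scalar, vector or matrix $x=(x_n)$ over $K_\infty$, put
$$\hgt(x)=\lim_n\int\log^+\|x_n\|_v\,d\mu_n.$$
Let $\theta\in[0,1]$ be the limit of the $\mu_n$-mass of the archimedean absolute values.

We have $\hgt(xy)\le\hgt(x)+\hgt(y)$. For non-zero scalars, the product formula gives $\hgt(x^j)=|j|\hgt(x)$ for all $j\in\Z$. Also $\hgt(x+y)\le\hgt(x)+\hgt(y)+\theta\log2$, and a root of a monic polynomial has height at most $\theta\log2$ plus the sum of the heights of the coefficients. So the scalars of finite height form an algebraically closed field. It contains the entries of $z=(z_n)$, hence it contains $\Bbbk$. If $\theta=0$, the scalars of height zero also form an algebraically closed field.

\begin{lemma}\label{eigen}
Some element of $\rho\psi_\infty(\Gamma)$ has an eigenvalue of positive height.
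\end{lemma}

\begin{proof}
If $\theta>0$, then $K_n=\overline\Q$ and $\Lambda_n$ is bounded for almost all $n$. The group $\rho\psi_n(\Gamma)$ is not virtually solvable, and the lemma follows from Theorem \ref{gap}(1).

If $\theta=0$, then either $\Lambda_n\to\infty$, or almost all $E_n$ are function fields. In both cases $\hgt(z)=1$. If all eigenvalues had height zero, so would all traces, and hence all elements of $\Bbbk$. This would give $\hgt(z)=0$.
\end{proof}

{\it Step 3. The system of lengths.} Choosing representatives for the coefficients, we regard a polynomial over $\Bbbk$ as a polynomial over $K_n$. Any finitely many polynomial identities on $\G$, $\mathbf B$, $\mathbf T$ or $\mathbf U$ then hold over $K_n$, and over its extensions, for almost all $n$. In particular we obtain representations $\rho_i$ of $\G(K_n)$. For $v\in V_n$ put
$$\kappa_i(a)(v)=\log\|\rho_i(a)\|_v,\qquad\beta_i(y)(v)=\log\|\rho_i(y)x_i\|_v.$$
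We have $\kappa_i\ge0$ since the determinants are $1$. Each pair $(\kappa_i,\beta_i)$ is a system of lengths on $(V_n,\mu_n)$. We show that the sum of these $b$ systems is a gauge.

In the following pointwise estimates, $O(1)$ denotes a term of modulus at most $\zeta_n(v)$. Here $\lim_n\int\zeta_n\,d\mu_n<\infty$, and $\zeta_n$ does not depend on the variable elements $a,a',y,y'$. Examples are constants supported on the archimedean absolute values, and $\log^+|x_n|_v$ for a fixed $x\in\Bbbk$. Thus a fixed polynomial $P$ over $\Bbbk$ satisfies $\log^+|P(x)|_v\le\deg P\cdot\log^+\|x\|_v+O(1)$.

{\it Step 4. Property (A).} By Lemma \ref{sum}, it suffices to treat a single $i$. By Burnside's theorem, $\rho_i(\G)$ spans the matrix algebra. Since $\G$ is irreducible and $\psi_\infty(\Gamma)$ is dense, $\rho_i\psi_\infty(\Gamma)$ is not contained in a finite union of proper subspaces. So, for any $q\ge d_i^2$, we can choose $f_1,\dots,f_q\in\Gamma$ one after another so that any $d_i^2$ of the matrices $\rho_i\psi_\infty(f_j)$ form a basis of $M_{d_i}(\Bbbk)$.

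Fix $a$, $y$ and $v$. Taking a largest entry of $\rho_i(a)$ and a largest coordinate of $\rho_i(y)x_i$, we find a matrix unit $E$ with
$$\log\|\rho_i(a)E\rho_i(y)x_i\|_v\ge\kappa_i(a)+\beta_i(y)-O(1).$$
The matrix $E$ is a linear combination of any $d_i^2$ of the $\rho_i(f_j)$, with coefficients from a fixed finite subset of $\Bbbk$. Hence all but at most $d_i^2$ indices $j$ satisfy
$$\beta_i(af_jy)\ge\kappa_i(a)+\beta_i(y)-O(1).$$
For these $j$, the integrand of $\Delta_n(af_j,y)$ at $v$ is $O(1)$. For the others it is at most $\kappa_i(a)+\kappa_i(a^{-1})+O(1)$. Averaging over $j$ and integrating gives (A) with $\epsilon=d_i^2/q$.

{\it Step 5. Property (R).} Write $\bar\kappa=\sum_i\kappa_i$. Consider the morphism that sends $w\in\mathbf U$ to the first rows of $\rho_1(w),\dots,\rho_b(w)$. It is the orbit map of a tuple of lowest weight vectors in the dual representations. The common stabilizer of their lines is the opposite Borel subgroup, so the map is injective on points. Its image is closed, because orbits of unipotent groups in affine varieties are closed. A bijective orbit map is finite, so our morphism is finite.

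Therefore each entry of $\rho_i(w^{\pm1})$ satisfies a monic equation whose coefficients are polynomials over $\Bbbk$ in the entries of the first rows. Consequently there is a constant $C$ such that
\begin{equation}\label{rows}
\bar\kappa(w^{\pm1})\le C\max_i\log^+\|\text{first row of }\rho_i(w)\|_v+O(1).
\end{equation}

Suppose that $ay=a'y'$, and fix $v$. Put $\delta_i=\kappa_i(a)+\beta_i(y)-\beta_i(ay)\ge0$, and define $\delta_i'$ in the same way. Over the completion of $K_n$ at $v$, take Iwasawa decompositions \cite[\S8]{St}
$$y=qp,\qquad y'=q'p',\qquad ay=q''p''.$$
Here $p,p',p''$ lie in $\mathbf B$. The elements $q,q',q''$ are integral if $v$ is non-archimedean, and lie in a fixed compact subgroup of $\G(\mathbb C)$ otherwise. So $\bar\kappa$ is $O(1)$ on them and on their inverses.

Write $(q'')^{-1}aq=p''p^{-1}=tw$, with $t\in\mathbf T$ and $w\in\mathbf U$. Since $\mathbf B$ acts on $x_i$ through $\chi_i$,
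\begin{equation}\label{torus}
\log|\chi_i(t)|_v=\beta_i(ay)-\beta_i(y)+O(1)=\kappa_i(a)-\delta_i+O(1).
\end{equation}
The first row of $\rho_i(tw)$ is $\chi_i(t)$ times the first row of $\rho_i(w)$, and $\kappa_i(tw)\le\kappa_i(a)+O(1)$. So the logarithm of the norm of the first row of $\rho_i(w)$ is at most $\delta_i+O(1)$. By (\ref{rows}),
$$\bar\kappa(w^{\pm1})\le C\sum_i\delta_i+O(1).$$
The same estimates hold for $(q'')^{-1}a'q'=t'w'$.

Every weight is a rational combination of the $\chi_i$. So (\ref{torus}) gives
$$\bar\kappa(t^{-1}t')\le C\sum_i\big(|\kappa_i(a)-\kappa_i(a')|+\delta_i+\delta_i'\big)+O(1).$$
Since $a^{-1}a'=q\,w^{-1}(t^{-1}t')\,w'(q')^{-1}$, the same bound holds for $\bar\kappa(a^{-1}a')$, with a larger $C$. Integrating over $v$ gives (R).

{\it Step 6. Property (S).} We work in $M_d(\Bbbk)$. For $u\in\Gamma$, write $x^u=\rho\psi_\infty(u)^{-1}\,x\,\rho\psi_\infty(u)$. Note that $\hgt(x^u)\le\hgt(x)+C|u|$.

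Let $g\in\Gamma$ be given by Lemma \ref{eigen}, and let $\lambda_1,\dots,\lambda_d$ be the eigenvalues of $\rho\psi_\infty(g)$. Write $i\sim l$ if $\hgt(\lambda_i/\lambda_l)=0$. This is an equivalence relation. It has at least two classes, since otherwise each $\lambda_i^d=\prod_l(\lambda_i/\lambda_l)$ would have height zero.

Take a basis in which the semisimple part $s$ of $\rho\psi_\infty(g)$ is diagonal. Let $W$ be the set of matrices $x$ such that, in this basis, $x_{il}=0$ whenever $i\not\sim l$. It is a proper subalgebra of $M_d(\Bbbk)$.

\begin{lemma}\label{escape}
There are $\eta>0$ and $C$ such that, for all $x\in M_d(\Bbbk)$ and $j\ge2$:
\begin{enumerate}
\item if $x\notin W$, then $\hgt(x)+\hgt(x^{g^j})\ge\eta j-C\log j$;
\item if $x\in W$, then $\hgt(x)\le\hgt(x^{g^j})+C\log j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The change of basis alters heights by a bounded amount. By the binomial formula, the $\pm j$-th powers of the unipotent part of $\rho\psi_\infty(g)$ have height at most $C\log j$. So we may replace $x^{g^j}$ by $x'=s^{-j}xs^j$, whose entries are $x'_{il}=x_{il}(\lambda_l/\lambda_i)^j$.

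If $x_{il}\ne0$ and $i\not\sim l$, then
$$j\hgt(\lambda_l/\lambda_i)\le\hgt(x_{il}^{-1})+\hgt(x'_{il})\le\hgt(x)+\hgt(x').$$
This gives (1). If $x\in W$, then $\|x\|_v\le\|x'\|_v\max_{i\sim l}|\lambda_i/\lambda_l|_v^j$ for every $v$. So $\hgt(x)\le\hgt(x')$, which gives (2).
\end{proof}

Put $W_\infty=\bigcap_{f\in\Gamma}W^f$. It is the intersection of finitely many conjugates $W_1,\dots,W_p$ of $W$. Lemma \ref{escape} holds for each $W_l$ and the corresponding conjugate $g_l$ of $g$, with common constants. The set $\rho^{-1}(W_\infty)$ is a closed subgroup of $\G(\Bbbk)$, and it is normal by density. It is proper since $\rho(\G)$ spans $M_d(\Bbbk)$. Hence it is trivial.

We prove the following statement by induction on $t$. There is $C_t$ such that, for every large $m$, there are $u\in\Gamma$ with $|u|\le C_tm$ and a linear subspace $Y\subset M_d(\Bbbk)$ with these two properties:
\begin{itemize}
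\item $Y$ contains every $x$ with $\hgt(x)\le m$ and $\hgt(x^u)\le m$;
\item $Y\subset W_\infty$, or $\dim Y\le d^2-t$.
\end{itemize}

For $t=0$, take $u=1$ and $Y=M_d(\Bbbk)$. Assume the statement for $t$, and take $u$ and $Y$ for $2m$ in place of $m$. If $Y\subset W_\infty$, keep them. Otherwise $Y^u\not\subset W_\infty$, so $Y^u\not\subset W_l$ for some $l$. Put
$$u'=ug_l^{Qm},\qquad Y'=\{x\in Y\mid x^u\in W_l\},$$
where the integer $Q$ is chosen below. Then $\dim Y'<\dim Y$.

Suppose that $\hgt(x),\hgt(x^{u'})\le m$. We have $\hgt(x^u)\le C'm$, where $C'$ does not depend on $m$ or $Q$. Fix $Q$ with $\eta Q\ge C'+2$. For large $m$, Lemma \ref{escape}(1) forces $x^u\in W_l$. Lemma \ref{escape}(2) then gives
$$\hgt(x^u)\le m+C\log(Qm)\le2m.$$
So $x\in Y$, and hence $x\in Y'$. This completes the induction.

For $t=d^2$ we get $Y\subset W_\infty$. If $\|c\|,\|u^{-1}cu\|\le m$, then $x=\rho\psi_\infty(c)$ satisfies $\hgt(x),\hgt(x^u)\le m$. So $x\in W_\infty$, and $\psi_\infty(c)=1$. This proves (S), and with it Proposition \ref{gauge}. \qed

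\section{Examples}

\subsection{Linear acylindrically hyperbolic groups}\label{sec.ah}

\begin{proof}[Proof of Theorem \ref{ah}]
An infinite normal subgroup of $G$ is acylindrically hyperbolic \cite[Corollary 1.5]{O}, hence not solvable. So $G$ is of linear type. By Theorem \ref{uniform}, $\xi(G)$ is well-ordered, of order type at most $\omega^\omega$.

For the lower bound we use free products, as in \cite[Section 4]{FS}. The group $G$ has a maximal finite normal subgroup \cite{DGO}. The quotient by it is again linear and acylindrically hyperbolic, and has the same set $\xi$. So we may assume that this subgroup is trivial.

Put $G_j=G*F_j$, where $F_j$ is free of rank $j\ge0$. Each $G_j$ is acylindrically hyperbolic and has no non-trivial finite normal subgroup. By Hull and Osin \cite[Corollary 1.7 and Section 5]{HO}, it has no non-trivial mixed identity. Equivalently, there are retractions $r_n:G_{j+1}=G_j*\Z\to G_j$ which are eventually injective on every finite set.

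For $j\ge1$, the action on the Bass--Serre tree shows that $G_j$ is of hyperbolic type, with $M=2$. So Proposition \ref{fixed}(2) applies to every $G_j$. For any generating set $S$ of $G_{j+1}$, it gives
$$\lim_n e(G_j,r_n(S))=e(G_{j+1},S).$$
Sambusetti \cite{Sa} proved that, for any generating set, a non-trivial free product other than $\Z_2*\Z_2$ has a larger growth rate than each of its proper quotients. So every term on the left is smaller than the limit.

Thus every point of $\xi(G_{j+1})$ is an accumulation point of $\xi(G_j)$. The $j$-th derived set of $\xi(G)$ in $\R$ is therefore non-empty, and the order type of $\xi(G)$ is at least $\omega^j$ for every $j$.
\end{proof}

\subsection{Lattices}\label{sec.lattice}

\begin{proof}[Proof of Theorem \ref{lattice}]
The lattices are finitely generated. Dividing the Lie group by its center and its compact factors changes each lattice by a finite normal subgroup, which does not affect $\xi$. By the Borel density theorem, each lattice is then dense in a semisimple algebraic subgroup of $GL_d$, where $d$ is the dimension of the quotient. So it has no non-trivial unipotent normal subgroup, and Theorem \ref{uniform} applies.
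\end{proof}

For instance, some generating set of $SL_d(\Z)$ realizes $\inf\xi(SL_d(\Z))$. Also, the growth rates of the fundamental groups of all orientable hyperbolic $3$-manifolds of finite volume form one well-ordered set. Discreteness plays no role: Theorem \ref{uniform} applies equally to all finitely generated subgroups of a compact Lie group.

\subsection{Products}

Hyperbolic groups are equationally Noetherian \cite{RW}, and this property passes to subgroups and to finite direct products. So Theorem \ref{main} applies to every finitely generated subdirect product of finitely many non-elementary hyperbolic groups and groups of linear type.

The finiteness theorem \cite[Theorem 7.1]{F} does not extend to products. In $F_4\times F_2$, take a basis of $F_4$ together with $a,a^j,b$ and all their inverses, where $a,b$ is a basis of $F_2$ and $j\ge2$. These generating sets lie in infinitely many orbits of the automorphism group, and they all have growth rate $7$.

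We end with two cases that our method does not reach. The second contains the case of Sol manifolds, which was left open in \cite{F}.

\begin{question}
Is $\xi(G)$ well-ordered for every finitely generated, equationally Noetherian, acylindrically hyperbolic group $G$? Is it well-ordered for every finitely generated linear group $G$?
\end{question}

\begin{thebibliography}{BDHS}

\bibitem[AMS]{AMS}
H. Abels, G. A. Margulis, G. A. Soifer, Semigroups containing proximal linear maps. Israel J. Math. 91 (1995), 1--30.

\bibitem[AL]{AL}
G. N. Arzhantseva, I. G. Lysenok, A lower bound on the growth of word hyperbolic groups. J. London Math. Soc. 73 (2006), 109--125.

\bibitem[BMR]{BMR}
G. Baumslag, A. Myasnikov, V. Remeslennikov, Algebraic geometry over groups I. J. Algebra 219 (1999), 16--79.

\bibitem[BDHS]{BDHS}
I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz, Globally valued fields: foundations. Preprint, 2024.

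\bibitem[Be]{Be}
Y. Benoist, Propri\'et\'es asymptotiques des groupes lin\'eaires. Geom. Funct. Anal. 7 (1997), 1--47.

\bibitem[Ber]{Pi}
M.-J. Bertin et al., Pisot and Salem numbers. Birkh\"auser, 1992.

\bibitem[BG]{BG}
E. Bombieri, W. Gubler, Heights in Diophantine geometry. Cambridge University Press, 2006.

\bibitem[Br]{Br}
E. Breuillard, A height gap theorem for finite subsets of $GL_d(\overline\Q)$ and nonamenable subgroups. Ann. of Math. 174 (2011), 1057--1110. arXiv:0804.1391.

\bibitem[BV]{BV}
E. Breuillard, P. P. Varj\'u, Entropy of Bernoulli convolutions and uniform exponential growth for linear groups. arXiv:1510.04043.

\bibitem[DGO]{DGO}
F. Dahmani, V. Guirardel, D. Osin, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. Mem. Amer. Math. Soc. 245 (2017), no. 1156.

\bibitem[EMO]{EMO}
A. Eskin, S. Mozes, H. Oh, On uniform exponential growth for linear groups. Invent. Math. 160 (2005), 1--30.

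\bibitem[FK]{FK}
E. Fioravanti, A. Kerr, Short positive loxodromics in graph products. arXiv:2410.06751.

\bibitem[F]{F}
K. Fujiwara, The rates of growth in an acylindrically hyperbolic group. Groups Geom. Dyn. 19 (2025), 109--167. arXiv:2103.01430.

\bibitem[FS]{FS}
K. Fujiwara, Z. Sela, The rates of growth in a hyperbolic group. Invent. Math. 233 (2023), 1427--1470. arXiv:2002.10278.

\bibitem[Go]{Go}
S. Gou\"ezel, Exponential bounds for random walks on hyperbolic spaces without moment conditions. Tunis. J. Math. 4 (2022), 635--671.

\bibitem[HO]{HO}
M. Hull, D. Osin, Transitivity degrees of countable groups and acylindrical hyperbolicity. Israel J. Math. 216 (2016), 307--353.

\bibitem[K]{K}
A. Kerr, Product set growth in virtual subgroups of mapping class groups. arXiv:2103.12643.

\bibitem[O]{O}
D. Osin, Acylindrically hyperbolic groups. Trans. Amer. Math. Soc. 368 (2016), 851--888.

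\bibitem[RW]{RW}
C. Reinfeldt, R. Weidmann, Makanin--Razborov diagrams for hyperbolic groups. Ann. Math. Blaise Pascal 26 (2019), 119--208.

\bibitem[Sa]{Sa}
A. Sambusetti, Growth tightness of free and amalgamated products. Ann. Sci. \'Ecole Norm. Sup. 35 (2002), 477--488.

\bibitem[SS]{SS}
R. Sauer, E. Schesler, An acylindrically hyperbolic group of non-uniform exponential growth. arXiv:2606.15945.

\bibitem[Sp]{Sp}
T. A. Springer, Linear algebraic groups. Second edition, Birkh\"auser, 1998.

\bibitem[St]{St}
R. Steinberg, Lectures on Chevalley groups. Yale University, 1968.

\bibitem[V]{V}
E. B. Vinberg, Rings of definition of dense subgroups of semisimple linear groups. Math. USSR Izv. 5 (1971), 45--55.

\bibitem[WY]{WY}
R. Wan, W. Yang, Uniform exponential growth for groups with proper product actions on hyperbolic spaces. arXiv:2307.08400.

\bibitem[Y]{Y}
T. Yukita, On the continuity of the growth rate on the space of Coxeter systems. arXiv:2011.09953.

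\end{thebibliography}
\end{document}
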